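# Decay at the linearized rate for large renormalized solutions of the Boltzmann equation in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation in $\mathbb R^3$ for hard spheres or cutoff hard potentials, with arbitrary data of finite entropy relative to a Maxwellian $\mu$. We prove that the DiPerna–Lions solutions satisfy $\|\sqrt{F(t)}-\sqrt\mu\|_{L^2}\to0$. For data in $\dot B^{-\varrho}_{2,\infty}$ with $0<\varrho<3/2$, they decay at the optimal rate $t^{-\varrho/2}$, in time average and in a truncated distance. For localized data the rate is $t^{-3/4+\varepsilon}$. We assume no smallness, regularity, higher moments, or upper or lower bounds. The key is a pointwise inequality that bounds the collisions with the concentrated part of the gas by the entropy production and the determinant of a mass–momentum tensor.

## 1. Introduction

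### 1.1 Setting

We study
$$\mathcal TF:=(\partial_t+v\cdot\nabla_x)F=Q(F,F)=\iint (F'F'_*-FF_*)\,B\,d\sigma\,dv_*,\qquad x,v\in\mathbb R^3,$$
where $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ and
$$B=|v-v_*|^\gamma\, b(\cos\theta),\qquad \cos\theta=\tfrac{v-v_*}{|v-v_*|}\cdot\sigma,\qquad 0\le\gamma\le1,\qquad 0<b_0\le b\le b_1 .$$
Hard spheres correspond to $\gamma=1$ and constant $b$. We may take $b$ even.

Put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $G=F/\mu$, $X=GG_*$, $X'=G'G_*'$ and $d\Lambda=B\mu\mu_*\,d\sigma\,dv_*\,dv$. The local relative entropy and the local entropy production are
$$\mathsf H(t,x)=\int(G\log G-G+1)\,\mu\,dv,\qquad \mathsf D(t,x)=\frac14\int(X'-X)\log\frac{X'}X\,d\Lambda .$$

**Definition.** A *solution with entropy bound $H_0$* is a nonnegative $F\in C([0,\infty);L^1_{\rm loc}(\mathbb R^6))$ with the following properties.

1. $\mu\,\mathcal T\Phi(G)=\Phi'(G)Q(F,F)$ in distributions, for all $\Phi\in C^1$ with $|\Phi'(z)|\le C(1+z)^{-1/2}$.
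2. Mass and momentum are conserved up to a defect measure $\Sigma(t,dx)$ with values in the nonnegative symmetric matrices:
$$\partial_t\!\int F\,dv+\operatorname{div}\!\int vF\,dv=0,\qquad \partial_t\!\int vF\,dv+\operatorname{div}\Big(\int v\otimes v\,F\,dv+\Sigma\Big)=0 .$$
3. $\sup_t\int\mathsf H\,dx\le H_0$, $\ \int_0^\infty\!\!\int\mathsf D\,dx\,dt\le H_0$, and $\int\operatorname{tr}\Sigma(t,dx)\le2H_0$ for a.e. $t$.

Such a solution exists for every $F_0\ge0$ of finite relative entropy $H_0$, by the work of DiPerna–Lions, Lions and Lions–Masmoudi [DL, L1, LM]. See [Go] or [GST, §2.3] for this formulation. Uniqueness and energy conservation are not assumed. The class is invariant under forward time translation.

### 1.2 Previous results

*Small data.* The rate $t^{-3/4}$ for small localized perturbations is classical [U]. Guo–Wang [GW] treated data in negative Sobolev spaces. Sohinger–Strain [SS] obtained the optimal rate $t^{-\varrho/2}$ for data in $\dot B^{-\varrho}_{2,\infty}L^2_v$, without angular cutoff. See [LSX] for critical regularity. Duan–Huang–Wang–Yang [DHWY] allow large amplitude but require small entropy.

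*Large data, conditionally.* In bounded geometries, Desvillettes–Villani [DV] and Gualdani–Mischler–Mouhot [GMM] obtained rates under uniform smoothness and moment bounds. On the torus, Lee [Le] recently replaced smoothness by the uniform bounds $c\,e^{-C|v|^2}\le F\le C\langle v\rangle^{-k}$ with $k>7$. Such bounds are not known for general data.

*Large data, unconditionally.* In bounded geometries, compactness gives convergence of renormalized solutions to Maxwellians along subsequences, with no rate [De, L2].

To our knowledge, no unconditional rate of convergence to equilibrium was known for spatially inhomogeneous renormalized solutions. In $\mathbb R^3$, convergence in a global norm was not known either. This is the kinetic form of Leray's decay question for Navier–Stokes, where Schonbek [Sc] and Wiegner [W] obtained rates for large weak solutions. Sohinger and Strain take Wiegner's theorem as the benchmark for their range of exponents, but they treat only small smooth solutions.

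### 1.3 Results

Throughout, $F$ is any solution with entropy bound $H_0<\infty$.

**Theorem 1.** $\displaystyle\lim_{t\to\infty}\big\|\sqrt{F(t)}-\sqrt\mu\big\|_{L^2(\mathbb R^3\times\mathbb R^3)}=0.$

Finite entropy does not put $F-\mu$ in $L^2_xL^1_v$, so we truncate in order to state rates. Write
$$F=\mu(1+h)+f,\qquad h=\min(G,2)-1\in[-1,1],\qquad f=(F-2\mu)_+ ,$$
and define the subadditive functional
$$\Delta(\psi)=\Big\|\int\min(|\psi|,1)\,\langle v\rangle^2\mu\,dv\Big\|_{L^2_x}.$$
Then
$$\operatorname{dist}(F,\mu):=\Big\|\int\min(|F-\mu|,\mu)\,\langle v\rangle^2dv\Big\|_{L^2_x}=\Delta(h).$$
Let $\|\cdot\|$ be the norm of $L^2(dx\,\mu dv)$. Let $U(t)$ be the semigroup of the linearized Boltzmann equation on this space, and let $h_0=h(0)$.

**Theorem 2.** Let $0\le\varrho\le3/2$, and suppose that
$$\|U(t)h_0\|\le M(1+t)^{-\varrho/2}.\tag{1.1}$$
Put $\bar\varrho=\min(\varrho,1)$ and $\beta=\max\{\frac16+\frac{\bar\varrho}3,\ \bar\varrho-\frac14\}$, so that $\beta>\varrho/2$ when $\varrho<3/2$. Then for all $\varepsilon>0$ and $T\ge2$,
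$$\frac1T\int_0^T\Delta\big(h(t)-U(t)h_0\big)\,dt\le CT^{-\beta+\varepsilon},\tag{1.2}$$
$$\frac1T\int_0^T\operatorname{dist}(F(t),\mu)\,dt\le\begin{cases}CT^{-\varrho/2},&\varrho<3/2,\\ CT^{-3/4+\varepsilon},&\varrho=3/2.\end{cases}\tag{1.3}$$
The constant depends only on $B,H_0,M,\varrho,\varepsilon$. For $0<\varrho<3/2$ we also have:

- **(a)** $\operatorname{dist}(F(t),\mu)\le Ct^{-\varrho/2}$ outside a set of times of density zero.
- **(b)** If $\|U(t)h_0\|\ge c(1+t)^{-\varrho/2}$ for some $c>0$, then the left side of (1.3) is at least $c'T^{-\varrho/2}$ for large $T$, with $c'>0$. Such data exist for each $\varrho$, so the rate is optimal.

By (2.2) below, (1.1) holds under the Sohinger–Strain condition $h_0\in\dot B^{-\varrho}_{2,\infty}L^2(\mu dv)$. In particular it holds with $\varrho=3/p-3/2$ if $h_0\in L^p_xL^2(\mu dv)$ and $1\le p\le 2$. It holds with $\varrho=3/2$ for every finite-entropy datum that equals $\mu$ for large $|x|$.

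Both theorems rest on a new a priori estimate, which also controls the discarded part $f$. Put
$$A=\int(1,v)\otimes(1,v)\,f\,dv,\qquad \mathsf J=(\det A)^{1/3}.$$

**Theorem 3.** For $\varepsilon>0$, $p>1$ and every interval $I\subset[0,\infty)$ of length $T\ge2$,
$$\int_I\!\int\Big(\int h^4\mu\,dv+\mathsf J+\min\Big\{1,\int f\,dv\Big\}^p\Big)dx\,dt\le C(B,H_0,\varepsilon,p)\,T^\varepsilon .$$

Taking $p=4/3$ shows that (1.3) also holds with $\operatorname{dist}(F,\mu)$ replaced by $\|\min\{1,\int|F-\mu|\,dv\}\|_{L^{4/3}_x+L^2_x}$. That quantity involves no truncation inside the velocity integral.

We do not prove that the relative entropy itself tends to zero, nor that the rates hold at every time. At $\varrho=3/2$ we lose $T^\varepsilon$. Soft and non-cutoff kernels are not treated.

### 1.4 Method

The function $h$ solves the perturbation equation up to a source $S$, which comes from collisions involving $f$. Entropy production controls collisions that are far from detailed balance. It does not count the nearly balanced collisions in dense regions, and the direct estimate of $S$ grows like $\sqrt T$.

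Lemma 3.2 shows that such collisions force $f$ to be spread out in every velocity direction, so that their number is bounded by $\mathsf J$. Serre's compensated integrability [Se] bounds $\iint\mathsf J$ by the divergence of $A$, which is in turn a moment of $S$. This loop is sublinear, so it closes without smallness.

We also borrow several known devices. The square-root form of the entropy production, the logarithmic velocity cutoff, and the transfer of equi-integrability from $v$ to $x$ by dispersion come from the theory of hydrodynamic limits [BGL, GS]. Step 1 of Lemma 4.1 is a transport observability estimate, similar in spirit to [Le]. The iteration in Lemma 5.1 follows Vidav [V]; see also [Gu, GMM].

## 2. Notation and tools

Fix $0<\kappa\le1/40$, to be chosen small in terms of $\varepsilon$. Put
$$\lambda=10\kappa,\qquad m(v)=\mu\, e^{\kappa|v|^2},\qquad E=|v|^2+|v_*|^2 .$$
Implicit constants may depend on $B,H_0,\kappa$ and the parameters in the theorems, but never on $T$. The measure $\Lambda$ is invariant under exchange of the two particles, and under exchange of pre- and post-collisional velocities.

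The linearized operator is
$$L\phi=\iint(\phi+\phi_*-\phi'-\phi_*')B\mu_*\,d\sigma\,dv_*=\nu\phi-K\phi ,$$
where $\nu\simeq\langle v\rangle^\gamma$ and $\nu_0:=\inf\nu>0$. Let $|\cdot|_2$ and $|\cdot|_\nu$ be the norms of $L^2(\mu dv)$ and $L^2(\nu\mu dv)$, and let $\|\cdot\|_\nu$ be the norm of $L^2(dx\,\nu\mu dv)$. Let $P$ be the orthogonal projection of $L^2(\mu dv)$ onto $\operatorname{span}\{1,v,|v|^2\}$, and write $\phi^\perp=\phi-P\phi$.

### 2.1 Published results that we use

**(T1) Spectral gap** [Gr, GS].
$$\langle L\phi,\phi\rangle=\tfrac14\int|\phi'+\phi_*'-\phi-\phi_*|^2d\Lambda\gtrsim|\phi^\perp|_\nu^2 .$$

**(T2) Kernel bounds** [Gr], [Gu, Lemma 3]. Write $K=K_2-K_1$, where $K_1\phi=\iint\phi_*B\mu_*$ and $K_2\phi=\iint(\phi'+\phi'_*)B\mu_*$. Their kernels are nonnegative and at most $Ck(v,w)\sqrt{\mu(w)/\mu(v)}$, where
$$k(v,w)=\big(|v-w|+|v-w|^{-1}\big)\exp\Big(-\frac{|v-w|^2}8-\frac{(|v|^2-|w|^2)^2}{8|v-w|^2}\Big).$$
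Moreover $\int k(v,w)e^{\alpha(|v|^2-|w|^2)}dw\le C_\alpha\langle v\rangle^{-1}$ for $0\le\alpha<1/4$.

Restrict the kernels to $|v|,|w|\le N$, $|v-w|\ge1/N$, and apply Schur's test to the remainder, with $\alpha=0$ and $\alpha=\frac14-\kappa$. It follows that $K_1$ and $K_2$ are each the sum of two operators. The first has a bounded, compactly supported kernel. The second has a nonnegative kernel and arbitrarily small norm on both $L^2(\mu dv)$ and $L^1(m\,dv)$.

**(T3) Compensated integrability** [Se, Theorem 2.3]. If $W$ is a smooth compactly supported field of nonnegative symmetric $4\times4$ matrices on $\mathbb R^4$, then
$$\int(\det W)^{1/3}\le C\|\operatorname{Div}W\|_{L^1}^{4/3}.\tag{2.1}$$

**(T4) Linear decay** [EP, U, Ka]. With $\omega(\xi)=\min(|\xi|^2,1)$, the contraction semigroup $U$ satisfies
$$\big|e^{-t(iv\cdot\xi+L)}\phi\big|_2\le Ce^{-c\omega(\xi)t}|\phi|_2 .\tag{2.2}$$

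**(T5) Kinetic Strichartz estimates** [CP, KT]; see [BBGL] for the range. If $1<p<2$, $\ell=\frac{2p}{3(p-1)}$ and $\alpha=\frac{2p}{p+1}$, then
$$\Big\|\int g(x-tv,v)\,dv\Big\|_{L^\ell_tL^p_x}\le C_p\|g\|_{L^\alpha_{x,v}} .$$

### 2.2 Elementary bounds

Define
$$q=\sqrt{X'}-\sqrt X,\qquad a(t,x)=\int|h|\langle v\rangle^2\mu\,dv\le4,\qquad \mathsf e=\mathsf D+a^4 .$$
Then $\Delta(h)=\|a\|_{L^2_x}$, and
$$\int q^2d\Lambda\le\mathsf D,\qquad |X'-X|\le q^2+2|q|\sqrt X,\qquad |Ph|\lesssim a\langle v\rangle^2,\qquad a^2\lesssim|h|_2^2\lesssim\mathsf H.\tag{2.3}$$
By Hölder's inequality, for any set $\mathcal C$ of collisions and any set $V$ of velocities,
$$\int_{\mathcal C}e^{4\kappa E}d\Lambda\lesssim\Lambda(\mathcal C)^{1-\lambda},\qquad\int_Ve^{4\kappa|v|^2}\mu\,dv\lesssim\Big(\int_V\mu\,dv\Big)^{1-\lambda}.\tag{2.4}$$
Where $G\ge2e^{\kappa|v|^2}$ we have $G\langle v\rangle^2\lesssim G\log G-G+1$. Using (2.4) on the rest of $\{G\ge2\}$, we get
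$$\int_{G\ge2e^{\kappa|v|^2}}F\langle v\rangle^2dv\lesssim\mathsf H,\qquad |A|\lesssim\int f\langle v\rangle^2dv\lesssim\mathsf H+\mathsf H^{1-\lambda}.\tag{2.5}$$

Approximate $\min(z,2)$ by functions $\Phi$ with $0\le\Phi'\uparrow1_{[0,2)}$. By (2.3), (2.5) and dominated convergence,
$$\mathcal Th=1_{G<2}\iint(X'-X)B\mu_*\,d\sigma\,dv_* .\tag{2.6}$$
The right side is locally integrable, so this equation also holds in integrated form along almost every characteristic.

Define $\Gamma$ and $S$ by
$$(\mathcal T+L)h=\Gamma+S,\qquad\Gamma=\iint(h'h_*'-hh_*)B\mu_*\,d\sigma\,dv_* .\tag{2.7}$$
Note that $P\Gamma=0$. Let $\mathcal B$ be the set of collisions with $\max(G,G_*,G',G_*')\ge2$. The integrand of $-Lh+\Gamma$ is $(1+h')(1+h_*')-(1+h)(1+h_*)$. It is bounded by $4$ and equals $X'-X$ outside $\mathcal B$. Hence
$$|S|\le\iint1_{\mathcal B}\,\big(4+1_{G<2}|X'-X|\big)B\mu_*\,d\sigma\,dv_* .\tag{2.8}$$

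## 3. Two pointwise inequalities

In this section $(t,x)$ is fixed, with $\mathsf H$ and $\mathsf D$ finite.

**Lemma 3.1.** We have
$$|h^\perp|_\nu^2+\int h^4\nu\mu\,dv+\Lambda(\mathcal B)\lesssim\mathsf e,\qquad |h|_\nu^2\lesssim a^2+\mathsf D,\tag{3.1}$$
$$|\nu^{-1/2}\Gamma|_2^2\lesssim\min\{\mathsf e,\ |h|_2^2|h|_\nu^2\},\qquad|\Gamma|_2\lesssim a,\qquad\int|\Gamma|\,m\,dv\lesssim|h|_2^2 .\tag{3.2}$$

*Proof.* Let $h_1,\dots,h_4$ denote $h,h_*,h',h_*'$. We claim that
$$|h'+h_*'-h-h_*|\lesssim|q|+\sum_{i<j}|h_ih_j| .$$
If all four values of $G$ are at most $2$, the left side equals $|X'-X-h'h_*'+hh_*|$, and $|X'-X|\le4|q|$. Otherwise, by symmetry, we may assume $G>2$, so $h=1$. Then either some other $|h_j|$ is at least $1/10$, or $X\ge1.8$ and $X'\le1.21$. In both cases the right side is at least $1/10$, while the left side is at most $4$. This proves the claim.

By the symmetries of $\Lambda$ and (T2), for every $\eta>0$,
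$$\sum_{i<j}\int h_i^2h_j^2\,d\Lambda\lesssim\langle(K_1+K_2)h^2,h^2\rangle\le\eta\int h^4\mu\,dv+C_\eta|h|_2^4 .$$
Hölder's inequality gives $|h|_2^4\le a^{4/3}(\int h^4\mu\,dv)^{2/3}$. So (T1) and Young's inequality yield, for every $\eta>0$,
$$|h^\perp|_\nu^2\le C\mathsf D+\eta\int h^4\mu\,dv+C_\eta a^4 .$$
Since $|h|\le|Ph|+\min(|h^\perp|,1)$, we also have $\int h^4\nu\mu\,dv\lesssim a^4+|h^\perp|^2_\nu$. Taking $\eta$ small bounds the first two terms of (3.1). The rest of (3.1) follows from $\Lambda(\mathcal B)\le4\int h^4\nu\mu\,dv$ and $a\le4$.

By Cauchy–Schwarz, $|\nu^{-1/2}\Gamma|_2^2\le4\int h^2h_*^2\,d\Lambda$. This is $\lesssim\int h^4\nu\mu\,dv$, and also $\lesssim|h|_2^2|h|_\nu^2$. Similarly,
$$|\Gamma|_2^2\lesssim\int(1+E)^{1/2}h^2h_*^2\,d\Lambda\lesssim a^2,\qquad\int|\Gamma|\,m\,dv\le2\int e^{\kappa E}|hh_*|\,d\Lambda\lesssim|h|_2^2 .\qquad\square$$

Call a pair $(v,v_*)$ **heavy** if $G(v)<2$ and $X\ge64e^{\kappa E}$. The collision rate of heavy pairs is
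$$\mathsf N=\int_{\rm heavy}X\,d\Lambda .$$
A heavy pair has $G_*\ge32e^{\kappa|v_*|^2}$. Hence (2.5) gives
$$\mathsf N\le\int_{\rm heavy}Xe^{|v|^2/5}\,d\Lambda\lesssim\mathsf H .\tag{3.3}$$
The next lemma replaces $\mathsf H$ by quantities that are almost integrable in time.

**Lemma 3.2 (key inequality).** $\ \mathsf N\lesssim\mathsf D+\mathsf J$.

*Proof.* We may assume $\rho:=\int f\,dv>0$. Let $u$ and $\Theta$ be the mean and covariance matrix of $f/\rho$, and put $\vartheta=(\det\Theta)^{1/3}$. Then $\det A=\rho^4\det\Theta$, so $\mathsf J=\rho^{4/3}\vartheta$.

*Step 1: unbalanced pairs.* Consider the band
$$\{\sigma\in\mathbb S^2:\ |\sigma\cdot(v+v_*)|\le\kappa|v+v_*|\},$$
which has area $4\pi\kappa$. Call a heavy pair *balanced* if $X'\ge X/4$ on at least half of the band. For any other heavy pair, $q^2\ge X/4$ on half of the band. Since $b_0\le b\le b_1$, these other pairs contribute $\lesssim\mathsf D$ to $\mathsf N$.

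*Step 2: a balanced pair makes $f$ large on part of its collision sphere.* We have $|v'|^2-|v_*'|^2=|v-v_*|(v+v_*)\cdot\sigma$ and $|v-v_*||v+v_*|\le E$. So on the band,
$$\mu',\ \mu_*'\le\sqrt{\mu\mu_*}\,e^{\kappa E/4}.$$
At points of the band where $X'\ge X/4$, it follows that
$$\max(F',F_*')\ge\tfrac12\sqrt{FF_*}\ge4\max(\mu',\mu_*'),\qquad\text{hence}\qquad\max(f',f_*')\ge\tfrac14\sqrt{FF_*}.$$
The map $\sigma\mapsto-\sigma$ exchanges $v'$ and $v_*'$. Thus, for a balanced pair, $f(v')\ge\frac14\sqrt{FF_*}$ on a set of $\sigma$ of area at least $\pi\kappa$.

Let $n$ be a unit eigenvector for the smallest eigenvalue of $\Theta$. Remove from this set the cap $\{1+\cos\theta\le\kappa/8\}$ and the zone $\{|(v'-u)\cdot n|\le\kappa|v-v_*|/32\}$. Each has area at most $\pi\kappa/4$, so a set of area at least $\pi\kappa/2$ remains.

*Step 3: change of variables.* Fix $v_*$. Let $V$ be the set of $v$ for which $(v,v_*)$ is balanced, and put
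$$I_j=\int_VF\,|v-v_*|^j\,dv .$$
On $V$ we have $F\le2\mu\le1$, so $F\le\sqrt F$ and $I_0\le2$. For fixed $\sigma$, the map $v\mapsto v'$ is injective on $\{\cos\theta>-1\}$, with Jacobian $(1+\cos\theta)/8$. Step 2 therefore gives
$$\sqrt{F_*}\,I_2\lesssim\iint1_{\{1+\cos\theta>\kappa/8\}}\,f(v')\,|(v'-u)\cdot n|^2\,dv\,d\sigma\lesssim\int f(w)\,|(w-u)\cdot n|^2dw\le\rho\vartheta .$$
In the same way, $\sqrt{F_*}\,I_0\lesssim\rho$.

*Step 4: interpolation.* For every $r>0$ we have $I_0\lesssim r^3+r^{-2}I_2$. Hence $I_0\lesssim I_2^{3/5}$, that is, $I_0\lesssim I_2^{1/2}I_0^{1/6}$. Also $I_1\le I_2^{1/2}I_0^{1/2}\lesssim I_2^{1/2}I_0^{1/6}$. Consequently
$$I_\gamma\le I_0+I_1\lesssim I_2^{1/2}I_0^{1/6}\lesssim\rho^{2/3}\vartheta^{1/2}F_*^{-1/3}=\mathsf J^{1/2}F_*^{-1/3}.$$
Heavy pairs have $F_*\le2f_*$. So the balanced pairs contribute at most
$$C\int F_*I_\gamma\,dv_*\lesssim\mathsf J^{1/2}\int f^{2/3}dv .$$
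Finally, put $z(v)=1+|\Theta^{-1/2}(v-u)|^2$. Hölder's inequality gives
$$\int f^{2/3}dv\le\Big(\int fz\,dv\Big)^{2/3}\Big(\int z^{-2}dv\Big)^{1/3}=C\rho^{2/3}\vartheta^{1/2}=C\mathsf J^{1/2}.\qquad\square$$

## 4. The space-time estimate

By time translation we work on $[0,T]$, with $T\ge2$. Write $[\phi]=\int_0^T\!\int\phi\,dx\,dt$. We know that $[\mathsf D]\le H_0$. By (2.3) and (3.3), $[\mathsf e]$ and $[\mathsf N]$ are finite.

In Lemmas 4.1 and 4.2, extend $h$ by zero outside $[0,T]$ and put
$$\delta_sh=h(t+s,x+sv,v)-h(t,x,v),\qquad\Xi=\int_{\mathbb R^7}|\delta_1h|^2\mu^{3/2}\,dv\,dx\,dt .$$
Let $\Pi_{\le r}$ and $\Pi_{>r}$ be the sharp Fourier projections in $x$ onto $|\xi|\le r$ and $|\xi|>r$.

**Lemma 4.1.** $\displaystyle\ [\mathsf e]+\int_0^T\|\min(|\nabla_x|,1)Ph\|^2dt\lesssim1+\Xi .$

*Proof. Step 1: gradients.* By (3.1),
$$\int|\delta_1Ph|^2\mu^{3/2}\lesssim\Xi+[\mathsf e].$$
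Under the Fourier transform in $(t,x)$, the operator $\delta_1$ is multiplication by $e^{i(\tau+v\cdot\xi)}-1$. Consider the set of $v$ in the unit ball where this multiplier has modulus at most $c\min(|\xi|,1)$. It lies in $O(1+|\xi|)$ slabs of width $O(c/(1+|\xi|))$, so it has measure $O(c)$.

All norms on the range of $P$ are equivalent. So for small $c$, this set carries at most half of $\int_{|v|\le1}|\widehat{Ph}|^2dv$. Plancherel's theorem gives
$$\int_0^T\|\min(|\nabla_x|,1)Ph\|^2dt\lesssim\Xi+[\mathsf e].\tag{4.1}$$

*Step 2: small values of $a$.* Let $0<r,\eta\le1$. From here on, constants are independent of $r$ and $\eta$. We have
$$\min(a,\eta)^4\lesssim|\Pi_{\le r}Ph|_2^4+\eta^2\big(|\Pi_{>r}Ph|_2^2+|h^\perp|_2^2\big).$$
By the Gagliardo–Nirenberg inequality and $\|h\|\lesssim1$,
$$\int|\Pi_{\le r}Ph|_2^4\,dx\lesssim\|h\|\,\|\nabla_x\Pi_{\le r}Ph\|^3\lesssim r\,\|\nabla_x\Pi_{\le r}Ph\|^2 .$$
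Therefore (4.1) gives
$$[\min(a,\eta)^4]\lesssim(r+\eta^2r^{-2})(\Xi+[\mathsf e]).\tag{4.2}$$

*Step 3: large values of $a$.* Pointwise, $|h|\le C\eta^{-1}a\langle v\rangle^2+1_{a\le\eta}|h^\perp|$. By Cauchy–Schwarz,
$$\int a(t+s,x+sv)\langle v\rangle^4\mu\,dv\lesssim s^{-3/2}\|a(t+s)\|_{L^2_x}\lesssim s^{-3/2}.$$
So there is an integer $s$, depending only on $\eta$ and $H_0$, such that
$$a(t,x)\le\frac\eta2+\int|\delta_sh|\langle v\rangle^2\mu\,dv+\int\big(1_{a\le\eta}|h^\perp|\big)(t+s,x+sv,v)\,\langle v\rangle^2\mu\,dv .$$
On $\{a>\eta\}$, absorb the first term, square and integrate. The triangle inequality gives $\int|\delta_sh|^2\mu^{3/2}\le s^2\,\Xi$. Using (3.1) and $a\le4$, we obtain
$$[a^41_{a>\eta}]\lesssim[a^21_{a>\eta}]\lesssim s^2\,\Xi+[\mathsf D]+[\min(a,\eta)^4].$$

Together with (4.2), this yields
$$[\mathsf e]\le C\big(1+s^2\,\Xi+(r+\eta^2r^{-2})(\Xi+[\mathsf e])\big).$$
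Choose $r$ small, then $\eta$ small, and absorb $[\mathsf e]$. Then apply (4.1). $\square$

**Lemma 4.2.** $\ \Xi\lesssim1+[\mathsf N]^{1/2}$.

*Proof.* By (2.3) and (2.6), on $(0,T)$ we have $|\mathcal Th|\le g_1+g_2$, where
$$g_1=\iint\big(q^2+2|q|\sqrt X\,1_{\rm heavy}\big)B\mu_*,\qquad g_2=16\iint|q|\,e^{\kappa E/2}B\mu_* .$$
Cauchy–Schwarz gives $\int g_1\mu\,dv\le\mathsf D+2\sqrt{\mathsf D\mathsf N}$ and $\int g_2^2\mu^{3/2}dv\lesssim\mathsf D$. Since $|\delta_1h|\le2$, for $0\le t\le T-1$ we have
$$|\delta_1h|^2\lesssim\int_0^1(g_1+g_2^2)(t+s,x+sv,v)\,ds .$$
The remaining times contribute $\lesssim\sup_t\|h\|^2\lesssim1$ to $\Xi$. $\square$

**Lemma 4.3.** There is a function $S^\sharp\ge0$ such that
$$|S|\lesssim S^\sharp+\iint1_{\mathcal B}\,e^{2\kappa E}B\mu_*\,d\sigma\,dv_*,\qquad\Big[\int S^\sharp\langle v\rangle\mu\,dv\Big]\lesssim T^\lambda\big(1+[\mathsf N]^{1/2}\big).\tag{4.3}$$

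*Proof.* In (2.8), divide the collisions with $G<2$ into three classes.

- If $X'>Xe^{\kappa\langle v\rangle^2}$, then $\langle v\rangle|X'-X|\le\kappa^{-1}(X'-X)\log(X'/X)$.
- If $X'\le Xe^{\kappa\langle v\rangle^2}$ and the pair is heavy, then $\langle v\rangle|X'-X|\lesssim|q|\sqrt X\,e^{\kappa|v|^2}$.
- If $X'\le Xe^{\kappa\langle v\rangle^2}$ and the pair is not heavy, then $|X'-X|\lesssim e^{2\kappa E}$.

Let $S^\sharp$ be the integral of $|X'-X|B\mu_*$ over the first two classes. Hölder's inequality and (3.3) give $\int_{\rm heavy}Xe^{2\kappa|v|^2}d\Lambda\lesssim\mathsf N^{1-\lambda}\mathsf H^\lambda$. Hence
$$\int S^\sharp\langle v\rangle\mu\,dv\lesssim\mathsf D+\big(\mathsf D\,\mathsf N^{1-\lambda}\mathsf H^\lambda\big)^{1/2}.$$
Now integrate and use $[\mathsf H]\le H_0T$. $\square$

**Proposition 4.4.**
$$[\mathsf e]+[\mathsf N]+[\mathsf J]+\Big[\int S^\sharp\mu\,dv\Big]+\int_0^T\|\min(|\nabla_x|,1)Ph\|^2dt\lesssim T^{16\lambda}.\tag{4.4}$$

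*Proof.* By (4.3), (2.4) and (3.1),
$$\int|S|\langle v\rangle\mu\,dv\lesssim\int S^\sharp\langle v\rangle\mu\,dv+\mathsf e^{1-\lambda}.\tag{4.5}$$
In particular we may integrate (2.7) against $(1,v)\mu$. Subtract the result from the conservation laws for $F$. Viewing $\Sigma$ as the lower right block of a $4\times4$ matrix, we obtain
$$\operatorname{Div}_{t,x}(A+\Sigma)=-\int(1,v)\,S\mu\,dv .$$

Take $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$ and $\int|\chi'|\le2$. Fix $\zeta\in C_c^\infty(\mathbb R^3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,1]^3$. For $k\in\mathbb Z^3$, put $\zeta_k=\zeta(x/T-k)$ and $\Omega_k=\operatorname{supp}\zeta_k$.

Apply (2.1) to mollifications of $\chi\zeta_k(A+\Sigma)$. The determinant is monotone on nonnegative matrices, so $\Sigma$ can be dropped on the left side. Fatou's lemma then gives $[(\chi\zeta_k)^{4/3}\mathsf J]\lesssim d_k^{4/3}$, where
$$d_k=\int_0^T\Big\{\big(|\chi'|+T^{-1}\big)\int_{\Omega_k}\big(|A|\,dx+\operatorname{tr}\Sigma(t,dx)\big)+\int_{\Omega_k}\!\int|S|\langle v\rangle\mu\,dv\,dx\Big\}\,dt .$$

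The sets $\Omega_k$ have volume $CT^3$ and bounded overlap, and $\frac43(1-\lambda)\ge1$. So for $\phi\ge0$,
$$\Big\|\int_{\Omega_k}\phi\,dx\Big\|_{\ell^{4/3}_k}\lesssim\|\phi\|_{L^1},\qquad\Big\|\int_{\Omega_k}\phi^{1-\lambda}dx\Big\|_{\ell^{4/3}_k}\lesssim T^{3\lambda}\|\phi\|_{L^1}^{1-\lambda}.$$
The first bound also holds for measures. Combine these with (2.5), (4.5), (4.3) and Minkowski's inequality in $t$, and let $\chi\uparrow1$. This gives
$$[\mathsf J]^{3/4}\lesssim T^{3\lambda}+T^{4\lambda}[\mathsf e]^{1-\lambda}+T^\lambda\big(1+[\mathsf N]^{1/2}\big).$$

Lemmas 4.1 and 4.2 give $[\mathsf e]\lesssim1+[\mathsf N]^{1/2}$. Hence, by Lemma 3.2,
$$1+[\mathsf N]\lesssim1+[\mathsf J]\lesssim T^{16\lambda/3}\big(1+[\mathsf N]\big)^{2/3}.$$
Since $[\mathsf N]$ is finite, we conclude that $[\mathsf N]+[\mathsf J]\lesssim T^{16\lambda}$. Lemmas 4.1–4.3 bound the other terms. $\square$

**Proof of Theorem 3.** Since $\lambda$ is arbitrarily small, (3.1) and (4.4) handle the first two terms. For the third, it suffices to show that
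$$\min\Big\{1,\int f\,dv\Big\}\lesssim\mathsf e^{1-\lambda}+\mathsf N .\tag{4.6}$$
Indeed, if $p(1-\lambda)\ge1$, the $p$-th power of the left side is then $\lesssim\mathsf e+\mathsf N$.

Inequality (4.6) is trivial unless $a$ is below a small absolute constant. In that case $|h|\le1/2$ on a set $V$ filling at least half of the unit ball. Every pair with $v\in V$ and $G_*\ge256e^{\kappa|v_*|^2}$ is heavy, and $\int_VF|v-v_*|^\gamma dv\gtrsim1$. So these $v_*$ carry mass $\lesssim\mathsf N$. The rest of $f$ has mass $\lesssim\mathsf e^{1-\lambda}$, by (2.4) and (3.1). $\square$

## 5. Comparison with the linearized equation

Define the spaces
$$Y_p=L^1(m\,dv;L^p_x),\qquad Z_p=(L^p_x\cap L^2_x)\big(L^2(\mu dv)\big),\qquad p=1,2,$$
and abbreviate $L^1(0,T;Y_p)$ to $L^1Y_p$, and likewise for $Z_p$. Put
$$\mathcal R\phi=\int_0^te^{-\nu s}\phi(t-s,x-sv,v)\,ds,\qquad U*\phi=\int_0^tU(t-s)\phi(s)\,ds .$$
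The operator $\mathcal R$ maps $L^1Y_p$ into $L^1Y_p\cap L^\infty Y_p$, uniformly in $T$. By Minkowski's inequality, Cauchy–Schwarz and (2.2),
$$\Delta(\psi)\lesssim\|\psi\|_{Y_2}\lesssim\|\psi\|,\qquad\Delta(\psi)^2\lesssim\|\psi\|_{Y_1},\qquad\|U(t)\psi\|\lesssim(1+t)^{-3/4}\|\psi\|_{Z_1}.\tag{5.1}$$

**Lemma 5.1.** Let $p\in\{1,2\}$. Every $\phi\in L^1Y_p$ can be written as
$$\phi=(\mathcal T+L)\mathcal R\phi_1+\phi_2,\qquad\|\phi_1\|_{L^1Y_p}+\|\phi_2\|_{L^1Z_p}\lesssim\|\phi\|_{L^1Y_p}.$$

*Proof.* By (T2), there is an operator $K_0$ with bounded kernel supported in $|v|,|w|\le N$ such that
$$\mathcal W=(K\mathcal R)^3-(K_0\mathcal R)^3$$
has norm at most $1/2$ on $L^1Y_p$. Put
$$\psi=(1-\mathcal W)^{-1}\phi,\qquad\phi_1=\big(1+K\mathcal R+(K\mathcal R)^2\big)\psi,\qquad\phi_2=(K_0\mathcal R)^3\psi .$$
The identity holds because $(\mathcal T+L)\mathcal R=1-K\mathcal R$. The bound on $\phi_1$ is clear.

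For $\phi_2$, write $\bar g=\int|g|\,m\,dv$. Then $|K_0g|\lesssim1_{|v|\le N}\,\bar g$, and
$$\overline{\mathcal RK_0g}\lesssim\Psi\star\bar g,\qquad\Psi(s,y)=e^{-\nu_0s}s^{-3}1_{|y|\le Ns}\quad(s>0),$$
where $\star$ is convolution in $(t,x)$. We have $\Psi\in L^1_s(L^1_y\cap L^{4/3}_y)$, so Young's inequality gives $\Psi\star\Psi\in L^1_s(L^1_y\cap L^2_y)$. The bound on $\phi_2$ now follows from
$$|\phi_2|\lesssim1_{|v|\le N}\,\Psi\star\Psi\star\overline{\mathcal R\psi}.\qquad\square$$

Thus $\mathcal R\phi_1+U*\phi_2$ solves $(\mathcal T+L)w=\phi$ with $w(0)=0$. Solutions along characteristics are unique in $L^1\big(0,T;L^1(m\,dv;L^1_x+L^2_x)\big)$, by Gronwall's inequality applied to $w=\mathcal RKw$. This space contains all the solutions used below.

**Proposition 5.2.** Let $\varepsilon>0$, and let $\kappa$ be small enough. On $[0,T]$,
$$h=U(t)h_0+U*\Gamma+\mathcal RS_1+U*S_2+w,\tag{5.2}$$
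where
$$\|S_1\|_{L^1Y_1}+\|S_2\|_{L^1Z_1}\lesssim T^\varepsilon,\qquad\sup_t\|w\|_{Y_2}\lesssim T^{-1}.$$

*Proof.* Let $R^2=32\log T$. By (4.3) we can split $S=S^{\rm in}+S^{\rm out}$, with
$$|S^{\rm in}|\lesssim S^\sharp+e^{2\kappa R^2}\iint1_{\mathcal B}B\mu_*,\qquad|S^{\rm out}|\lesssim\iint1_{\mathcal B}1_{E>R^2}\,e^{2\kappa E}B\mu_* .$$
By (3.1) and (4.4),
$$\|1_{|v|\le R}S^{\rm in}\|_{L^1Y_1}\lesssim e^{3\kappa R^2}T^{16\lambda}=T^{256\kappa}\le T^\varepsilon .$$
Since $1_{E>R^2}e^{2\kappa E}\le T^{-2}e^{E/8}$, Cauchy–Schwarz gives
$$|S^{\rm out}|\lesssim T^{-2}\langle v\rangle^{1/2}e^{|v|^2/8}\Big(\iint1_{\mathcal B}B\mu_*\Big)^{1/2}.$$
Hence $\|S^{\rm out}(t)\|_{Y_2}\lesssim T^{-2}\|\mathsf e(t)\|_{L^1_x}^{1/2}$. As $[\mathsf e]\lesssim T$, we get $\|S^{\rm out}\|_{L^1Y_2}\lesssim T^{-1}$.

Now set
$$\tilde h=1_{|v|\le R}\,h+1_{|v|>R}\,e^{-\nu t}h_0(x-tv,v).$$
Then $\tilde h(0)=h_0$ and $(\mathcal T+L)\tilde h=\Gamma+1_{|v|\le R}S^{\rm in}+\phi$, where
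$$\phi=1_{|v|\le R}S^{\rm out}+K(h-\tilde h)-1_{|v|>R}(Kh+\Gamma).$$
For every $\psi$ we have $\|1_{|v|>R}\psi\|_{Y_2}\lesssim T^{-2}\|\psi\|$. Also $\|h\|+\|\Gamma\|\lesssim1$, by (2.3) and (3.2). Hence $\sup_t\|h-\tilde h\|_{Y_2}\lesssim T^{-2}$ and $\|\phi\|_{L^1Y_2}\lesssim T^{-1}$.

Apply Lemma 5.1 with $p=1$ to $1_{|v|\le R}S^{\rm in}$, which defines $S_1$ and $S_2$. Apply it with $p=2$ to $\phi$. By uniqueness, (5.2) holds with $w=h-\tilde h+\mathcal R\phi_1+U*\phi_2$. $\square$

**Lemma 5.3.** For some $c>0$,
$$|\widehat{U*\Gamma}(t,\xi)|_2^2\lesssim\int_0^te^{-c\omega(\xi)(t-s)}\,|\nu^{-1/2}\hat\Gamma(s,\xi)|_2^2\,ds .\tag{5.3}$$
Moreover,
$$\sup_\xi|\nu^{-1/2}\hat\Gamma(s,\xi)|_2\lesssim\|h(s)\|_\nu,\qquad\int_0^T\|\nu^{-1/2}\Gamma\|^2ds\lesssim[\mathsf e].\tag{5.4}$$

*Proof.* Let $\psi(s)=e^{-s(-iv\cdot\xi+L)}\psi_0$, and let $c$ be as in (2.2). The energy identity reads
$$\tfrac d{ds}\big(e^{c\omega s}|\psi|_2^2\big)+2e^{c\omega s}\langle L\psi,\psi\rangle=c\omega\, e^{c\omega s}|\psi|_2^2 .$$
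With (2.2) and (T1), it gives $\int_0^\infty e^{c\omega s}|\psi^\perp|_\nu^2\,ds\lesssim|\psi_0|_2^2$. Since $P\Gamma=0$,
$$\langle\widehat{U*\Gamma}(t),\psi_0\rangle=\int_0^t\langle\hat\Gamma(s),\psi^\perp(t-s)\rangle\,ds .$$
Cauchy–Schwarz yields (5.3). The bounds (5.4) follow from (3.2) and $\|h\|\lesssim1$. $\square$

**Lemma 5.4.** For every $\varepsilon>0$,
$$\int_0^T\Delta(\mathcal R\phi)\,dt\lesssim T^{1/4+\varepsilon}\big(1+\|\phi\|_{L^1Y_1}\big).$$

*Proof.* Extend $\phi$ by zero. For an integer $j\ge0$ and $t\in[j,j+1]$, we have $|\mathcal R\phi(t,x,v)|\le\Phi_j(x-tv,v)$, where
$$\Phi_j(y,v)=\int_0^{j+1}e^{-\nu_0(j-s)}|\phi(s,y+sv,v)|\,ds .$$
Put $c_j=\|\Phi_j\|_{Y_1}$. Then $\sum_jc_j\lesssim\|\phi\|_{L^1Y_1}$.

Take $p$ and $\alpha$ as in (T5), and let $g_j=\min(\Phi_j,1)\langle v\rangle^2\mu$. Then $\|g_j\|_{L^\alpha}^\alpha\lesssim c_j$, and $u_j:=\int g_j(x-tv,v)\,dv\le4$. Therefore
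$$\int_j^{j+1}\Delta(\mathcal R\phi)\,dt\lesssim\int_j^{j+1}\|u_j\|_{L^p_x}^{p/2}\,dt\lesssim c_j^{p/(2\alpha)}=c_j^{(p+1)/4}.$$
By Hölder's inequality, the sum over $j\le T$ is $\lesssim T^{(3-p)/4}(\sum_jc_j)^{(p+1)/4}$. Take $p$ close to $2$. $\square$

## 6. Proof of Theorem 2

In this section $\varepsilon>0$ is arbitrarily small and may change from line to line. Put $g(t)=U(t)h_0$ and
$$\mathcal A=1+\int_0^T\|h\|_\nu^2\,dt .$$
By (3.1) and (2.3),
$$\mathcal A\lesssim1+\int_0^T\Delta(h)^2dt\lesssim T .\tag{6.1}$$

**A square-integral bound.** Integrate (5.3) in $t$ and $\xi$, and split at $|\xi|=r\le1$. Since $\int_{|\xi|\le r}|\xi|^{-2}d\xi=4\pi r$, (5.4) gives
$$\int_0^T\|U*\Gamma\|^2dt\lesssim r\mathcal A+r^{-2}[\mathsf e].$$
Take $r=\mathcal A^{-1/3}$ and use (4.4). The last three terms of (5.2) are estimated by (5.1), noting that $(1+t)^{-3/4}\in L^2(0,\infty)$. We obtain
$$\int_0^T\Delta(h-g)^2dt\lesssim T^\varepsilon\mathcal A^{2/3}.\tag{6.2}$$
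By (6.1), it follows that $\mathcal A\lesssim\int_0^T\|g\|^2dt+T^\varepsilon\mathcal A^{2/3}$. Young's inequality and (1.1) then give
$$\mathcal A\lesssim T^{1-\bar\varrho+\varepsilon}.\tag{6.3}$$
So (6.2) and Cauchy–Schwarz yield
$$\frac1T\int_0^T\Delta(h-g)\,dt\lesssim T^{-\frac16-\frac{\bar\varrho}3+\varepsilon}.$$

**An integral bound.** By (3.2), $\|\Gamma\|_{L^1Y_1}\lesssim\mathcal A$. Lemma 5.1 and uniqueness give $U*\Gamma=\mathcal R\Gamma_1+U*\Gamma_2$, with $\|\Gamma_1\|_{L^1Y_1}+\|\Gamma_2\|_{L^1Z_1}\lesssim\mathcal A$. Thus
$$h-g=\mathcal R(S_1+\Gamma_1)+U*(S_2+\Gamma_2)+w .$$
By Lemma 5.4, (5.1) and (6.3),
$$\frac1T\int_0^T\Delta(h-g)\,dt\lesssim T^{-\frac34+\varepsilon}\mathcal A\lesssim T^{\frac14-\bar\varrho+\varepsilon}.$$

These two bounds prove (1.2). Then (1.3) follows from $\Delta(h)\le\Delta(h-g)+C\|g\|$.

**Proof of (a).** By (1.2) and Chebyshev's inequality, the set of $t\le T$ with $\Delta(h-g)>t^{-\varrho/2}$ has measure $\lesssim T^{1+\varrho/2-\beta+\varepsilon}$. This is $o(T)$ for small $\varepsilon$.

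**Proof of (b).** Let $g_1=\Pi_{\le1}Pg$. By Bernstein's inequality, $g_1$ is uniformly bounded for $|v|\le1$. Equivalence of norms on the range of $P$ then gives $\Delta(g_1)\gtrsim\|g_1\|$. With (2.2), this implies
$$\|g\|\lesssim\Delta(g)+\|g^\perp\|+e^{-ct}.$$
The energy identity gives $\int_{T/2}^T\|g^\perp\|^2dt\lesssim\|g(T/2)\|^2\lesssim T^{-\varrho}$. Hence $\frac1T\int_{T/2}^T\Delta(g)\,dt\gtrsim T^{-\varrho/2}$ for large $T$. By (1.2), the same holds for $\Delta(h)$.

For an example, take $F_0=\mu(1+u(x))$ with $\hat u=\eta|\xi|^{\varrho-3/2}1_{|\xi|\le1}$ and $\eta$ small. Then $|u|\le1/2$, the entropy is finite, and (1.1) holds. The function $\psi=e^{-t(iv\cdot\xi+L)}1$ satisfies $\psi^\perp(0)=0$ and
$$\tfrac12\tfrac d{dt}|\psi^\perp|_2^2+\langle L\psi,\psi\rangle\le C|\xi|\,|\psi^\perp|_2 .$$
By (T1), $\int_0^t\langle L\psi,\psi\rangle\,ds\lesssim|\xi|^2t$, and so $|\psi(t)|_2^2\ge1-C|\xi|^2t$. Integrating against $|\hat u|^2$ over $|\xi|^2\le c/(1+t)$ gives $\|g(t)\|\gtrsim(1+t)^{-\varrho/2}$.

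Any finite-entropy modification of $F_0$ on a bounded set of $x$ changes $g$ by $O(t^{-3/4})$. So there are arbitrarily large examples. $\square$

## 7. Proof of Theorem 1

We use Propositions 4.4 and 5.2 on translated intervals, with $\kappa$ fixed so that their losses are at most $T^{1/2}$.

**Step 1: low frequencies stay small.** For dyadic $r\le1$, let $\Pi_r$ be the projection onto $r/2<|\xi|\le r$, and put $y(t)=\|\Pi_rPh(t)\|$. By (2.2), there is $C_0\ge2$ such that $\Pi_rU(t)$ has operator norm at most $1/2$ for $t\ge\tau:=C_0r^{-2}$.

Apply (5.2) on $[t_0,t_0+2\tau]$. We have
$$\|\Pi_rP\psi\|\lesssim r^{3/2}\|\psi\|_{Y_1},\qquad\|\Pi_rU(t)\psi\|\lesssim r^{3/2}\|\psi\|_{Z_1},\qquad\|P\psi\|\lesssim\|\psi\|_{Y_2}.$$
By (5.3), (5.4) and (6.1), also $\|\Pi_r(U*\Gamma)\|\lesssim r^{3/2}\tau^{1/2}$. Since $r^{3/2}\tau^{1/2}+\tau^{-1}\lesssim r^{1/2}$, we get
$$y(t)\le\|\Pi_rU(t-t_0)h(t_0)\|+Cr^{1/2},\qquad t_0\le t\le t_0+2\tau .$$

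For $t\le2\tau$, take $t_0=0$. For $t>2\tau$, (3.1) and (4.4) provide $t_0\in[t-2\tau,t-\tau]$ with $\|h^\perp(t_0)\|^2\lesssim\tau^{-1/2}\lesssim r$. Then $y(t)\le\frac12y(t_0)+Cr^{1/2}$. Since $y$ is bounded, we conclude that $\sup_ty\le\|\Pi_rh_0\|+Cr^{1/2}$. Summing squares over dyadic scales gives
$$\sup_{t\ge0}\|\Pi_{\le r}Ph(t)\|^2\lesssim\|\Pi_{\le r}h_0\|^2+r .$$

**Step 2: time averages.** Combining Step 1 with (3.1) and (4.4), we have, uniformly in $t$,
$$\frac1T\int_t^{t+T}\|h\|^2ds\lesssim\|\Pi_{\le r}h_0\|^2+r+r^{-2}T^{-1/2}.\tag{7.1}$$

**Step 3: $\|h\|^2$ varies slowly.** By (2.5), (3.1) and $|h|_\nu\lesssim1$,
$$\int h^21_{G<2}X\,d\Lambda\lesssim|h|_\nu^2(1+\mathsf H)\lesssim\mathsf D+\mathsf H .$$
So (2.3) and (2.6) give
$$\int|h\,\mathcal Th|\,\mu\,dv\lesssim\mathsf D+\sqrt{\mathsf D\mathsf H}.$$
Put $\epsilon(t)=\int_t^\infty\!\int\mathsf D\,dx\,ds$, which tends to $0$. Integrating $\mathcal T(h^2)=2h\,\mathcal Th$ along characteristics gives
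$$\sup_{0\le s\le T}\big|\,\|h(t+s)\|^2-\|h(t)\|^2\big|\lesssim\epsilon(t)+\sqrt{T\epsilon(t)} .$$
Hence $\limsup_{t\to\infty}\|h(t)\|^2$ is bounded by a constant times the right side of (7.1). Letting $T\to\infty$ and then $r\to0$ shows that $\|h(t)\|\to0$.

**Step 4: removing the truncation.** For every $N\ge2$,
$$(\sqrt G-1)^2\le Nh^2+\frac C{\log N}\,(G\log G-G+1).$$
Therefore $\limsup_{t\to\infty}\|\sqrt{F(t)}-\sqrt\mu\|_{L^2}^2\le CH_0/\log N$. Let $N\to\infty$. $\square$
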